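\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{prob}[equation]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RR}{\mathfrak R_{\sec\ge 0}}
\newcommand{\MM}{\mathfrak M_{\sec\ge 0}}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\def\co{\colon\thinspace}

\begin{document}

\title[Rigid products and moduli spaces]
{Rigid products and moduli spaces of nonnegative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find connected components of moduli spaces of nonnegatively curved
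metrics, on manifolds with finite fundamental group, that cannot be
detected by Ricci curvature, by scalar curvature, or by the topology of
the soul. The main tool is a rigidity theorem: a closed Riemannian
product remains a product under all small nonnegatively curved
deformations, unless both factors have Killing fields. The applications
use its equivariant form.
\end{abstract}
\maketitle

\section{Introduction}

Let $\RR(M)$ be the space of complete metrics of $\sec\ge 0$ on a
manifold $M$, with the topology of $C^\infty$ convergence on compact
subsets, and let $\MM(M)$ be its quotient by the diffeomorphism group.
Components of $\MM(M)$ have been told apart in three ways. One can use
index theory of positive scalar curvature, following
Kreck--Stolz~\cite{KS}; see e.g.~\cite{KPT, DKT}. If $\pi_1(M)$ is
infinite, one can use the splitting theorem, as in~\cite{TW}. If $M$ is
open, one can use the soul: Belegradek--Kwasik--Schultz~\cite{BKS},
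building on~\cite{KPT}, showed that in the uniform topology the
diffeomorphism type of the pair $(M,\text{soul})$ is constant on
components.

For a closed manifold with finite fundamental group only the first
method applies, and it sees nothing but scalar curvature. There is a
similar gap in the existence problem. When the fundamental group is
finite, no known obstruction separates nonnegative curvature from almost
nonnegative curvature, and no vector bundle over a closed nonnegatively
curved manifold is known to lack a complete metric of $\sec\ge 0$. In
this paper we close the first gap. As far as we know, the invariants
below are the first ones for closed manifolds with finite fundamental
group that distinguish deformations through $\sec\ge 0$ from deformations
through $\Ric>0$, or through almost nonnegative curvature.

Our smallest examples are built from the Poincar\'e sphere $P=S^3/I$,
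where the binary icosahedral group $I$ acts on the unit quaternions by
left multiplication. The group $I$ has two inequivalent irreducible
representations on $\R^3$, both with image in $SO_3$: the action $\alpha$
by conjugation on the imaginary quaternions, and its Galois conjugate
$\beta$. The flat bundle $(S^3\times\beta)/I$ over $P$ is trivial as a
vector bundle, because $H^2(P;\Z_2)=0$. Thus each of $P\times\R^3$,
$P\times S^2$, $P\times S^3$ has two obvious metrics of $\sec\ge 0$. The
\emph{standard} one is the product metric. The \emph{twisted} one is the
quotient by $I$ of $S^3\times\beta$, $S^3\times S(\beta)$,
$S^3\times S(\beta\oplus\R)$, respectively, where $S(\cdot)$ denotes the
unit sphere.

\begin{thm}\label{thm: closed}
Let $M=P\times S^k$ with $k\in\{2,3\}$.\newline
\textup{(i)} The connected component of the twisted metric in $\MM(M)$
consists of locally product metrics, and does not contain the standard
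metric.\newline
\textup{(ii)} For every $\delta>0$ the components of these two metrics
are joined by a path of metrics with $\Ric>0$, $\sec\ge-\delta$ and
$\mathrm{diam}\le\pi$.
\end{thm}

In particular, no metric in the twisted component has positive curvature
at even one point. By contrast, $S^2\times S^2$ and $S^2\times S^3$ were
recently given metrics of positive curvature~\cite{BH, GFL}.

For open manifolds the same phenomenon shows that the soul, even together
with its metric and its embedding, does not determine the component.

\begin{thm}\label{thm: open}
The standard and the twisted metric on $P\times\R^3$ lie in different
connected components of $\MM(P\times\R^3)$, although both have soul
$P\times\{0\}$ and induce the same metric on it.
\end{thm}

The conclusion then also holds in the finer topology of uniform
$C^\infty$ convergence.

The next result is an analog for closed manifolds of the theorem
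of~\cite{BKS} quoted above, with $X$ in the role of the soul.

\begin{thm}\label{thm: Y}
There is a closed manifold $(Y,g_Y)$ of $\sec\ge 0$ with
$\pi_1(Y)\cong\Z_2^8$ that has the following properties.\newline
\textup{(i)} No metric in the component of $g_Y$ in $\MM(Y)$ has a
nonzero Killing field.\newline
\textup{(ii)} Let $(X,g)$, $(X',g')$ be closed simply-connected manifolds
of $\sec\ge 0$ with $X\times Y$ diffeomorphic to $X'\times Y$. If
$g+g_Y$ and $g'+g_Y$ lie in the same component of $\MM(X\times Y)$, then
$X'$ is diffeomorphic to $X$, and $g$, $g'$ lie in the same component
of $\MM(X)$.
\end{thm}

\begin{cor}\label{cor: infinite}
In every sufficiently large dimension there is a closed manifold $M$ with
finite fundamental group and infinitely many metrics of $\sec\ge 0$ that
lie in pairwise different components of $\MM(M)$, and in the same path
component of the space of metrics of positive scalar curvature.
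\end{cor}

All these results rest on the following rigidity theorem. Let $\K(M,g)$
denote the space of Killing fields of $(M,g)$.

\begin{thm}\label{thm: rigidity}
Let a finite group $\Gamma$ act isometrically on closed connected
manifolds $(M_1,b_1)$ and $(M_2,b_2)$, and suppose that
\[
\big(\K(M_1,b_1)\otimes\K(M_2,b_2)\big)^\Gamma=0 .
\]
Let $g_j$ be $\Gamma$-invariant metrics of $\sec\ge 0$ on $M_1\times M_2$
that converge to $b_1+b_2$ in the $C^\infty$ topology. Then for large $j$
there are $\Gamma$-equivariant diffeomorphisms $\phi_j$, converging to the
identity, such that $\phi_j^*g_j$ is a product metric.
\end{thm}

For trivial $\Gamma$ the hypothesis is that one of the factors has no
Killing field. It cannot be dropped, as the Cheeger deformation~\cite{Che}
of $S^2\times S^2$ along the diagonal $SO_3$-action shows. The closest
earlier work is that of Bourguignon--Deschamps--Sentenac~\cite{BDS} on the
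Hopf problem, who showed that in the absence of Killing fields an analytic
variation of a product metric cannot have positive curvature.
Theorem~\ref{thm: rigidity} describes all nearby metrics of $\sec\ge 0$.
The role of $\Gamma$ is that the hypothesis can be made to hold for
\emph{all} invariant metrics of $\sec\ge 0$ on the factors, and then local
rigidity propagates through an entire component.

Finally, we obtain an obstruction to the converse of the soul
theorem~\cite{CG} that survives every nonnegatively curved deformation of
the soul.

\begin{cor}\label{cor: converse}
Let $N$ be the total space of an oriented rank $6$ vector bundle over
$P\times S^3$ with nonzero Euler number. Then $N$ has no complete metric
of $\sec\ge 0$ whose soul lies in the twisted component of
$\MM(P\times S^3)$.
\end{cor}

Such a bundle is obtained by pulling back $TS^6$ via a degree one map. We
say nothing about souls in other components, so the converse of the soul
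theorem for finite fundamental groups remains open. Also, we have no
simply-connected version of Theorems~\ref{thm: closed}
and~\ref{thm: open}.

{\bf Structure of the paper.} Theorem~\ref{thm: rigidity} is proved in
Section~\ref{sec: rigidity}. Section~\ref{sec: closed} treats closed
manifolds and contains the proofs of Theorems~\ref{thm: closed},
\ref{thm: Y} and Corollary~\ref{cor: infinite}. In
Section~\ref{sec: open} we turn to souls, and prove
Theorem~\ref{thm: open} and Corollary~\ref{cor: converse}. Spaces of
metrics are metrizable, so we check continuity, openness and closedness
on sequences.

\section{Local rigidity of products}\label{sec: rigidity}

In this section we prove Theorem~\ref{thm: rigidity}. Set
$M=M_1\times M_2$ and $b=b_1+b_2$. We first move the slices of $M$ so that
their mean curvature vectors are nearly constant. The first variation of
the curvature of mixed planes then shows that these vectors are
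negligible, after which an integrated second variation is negative
definite.

Given a metric on $M$, let $\mu_1(x,y)\in T_y^*M_2$ be the restriction to
$T_yM_2$ of the covector dual to the mean curvature vector of
$M_1\times\{y\}$ at $(x,y)$. Define $\mu_2(x,y)\in T_x^*M_1$ in the same
way.

\begin{lem}\label{lem: gauge}
For large $j$ there are equivariant diffeomorphisms $\phi_j$, converging
to the identity in $C^\infty$, such that $\phi_j^*g_j$ has the following
property. For each $y\in M_2$ there is $a\in T_y^*M_2$ with
$|\mu_1(x,y)-a|\le |a|/2$ for all $x\in M_1$, and the same holds with the
factors interchanged.
\end{lem}

\begin{proof}
For $y\in M_2$ and a small map $f\co M_1\to T_yM_2$ consider the graph of
$\exp_y\circ f$, where $\exp$ refers to $b_2$. Take the $g_j$-mean
curvature vector of the graph, project it to $TM_2$, and parallel
translate the result to $y$ along radial geodesics. This defines a map
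$\mathcal H_j(y,f)\co M_1\to T_yM_2$.

The corresponding operator for $b$ vanishes at $f=0$, and its
linearization there is the Laplacian of $b_1$. For each $m\ge 0$ this is
an isomorphism from the $C^{m+2,1/2}$ maps of mean zero onto the
$C^{m,1/2}$ maps modulo constants. By the implicit function theorem with
parameter $y$, for large $j$ there is a unique small $f_{j,y}$ of mean zero
for which $\mathcal H_j(y,f_{j,y})$ is a constant $a_j(y)$. Moreover,
$f_{j,y}(x)$ is smooth in $(x,y)$ and tends to zero with all derivatives.
By uniqueness it is equivariant.

Hence $(x,y)\mapsto (x,\exp_yf_{j,y}(x))$ is an equivariant diffeomorphism
that converges to the identity. So the graphs are the fibers of an
equivariant submersion $v_j\co M\to M_2$ that converges to the projection.
Interchanging the factors gives $u_j\co M\to M_1$, and we set
$\phi_j=(u_j,v_j)^{-1}$.

The map $\phi_j$ takes $M_1\times\{y\}$ to the graph of
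$\exp_y\circ f_{j,y}$. The normal spaces of the graphs converge uniformly
to $TM_2$, and $\phi_j$ converges to the identity. Therefore, $\mu_1(x,y)$
differs from the dual of $a_j(y)$ by $o(1)|a_j(y)|$, uniformly in $x,y$.
The same applies to $\mu_2$.
\end{proof}

Next consider a metric $g=\bar g+h$, where $\bar g$ is a product metric
close to $b$ and $\e=\|h\|_{C^2}$ is small. Unless indicated otherwise,
covariant derivatives, norms, traces and integrals refer to $\bar g$.
Constants are uniform for $\bar g$ near $b$. The letters $X,Y$ denote
vectors in $TM_1$, and $V$ denotes a vector in $TM_2$. Sums over $X$ or $V$
run over orthonormal bases. Put
\begin{align*}
S_1(X,Y,V)&=\tfrac12\big((\nabla_Xh)(Y,V)+(\nabla_Yh)(X,V)\big),\\
A_1(X,Y,V)&=\tfrac12\big((\nabla_Xh)(Y,V)-(\nabla_Yh)(X,V)\big),\\
T_1(X,Y,V)&=(\nabla_Vh)(X,Y),\\
H_1(V)&=\textstyle\sum_X\big(S_1-\tfrac12T_1\big)(X,X,V).
\end{align*}
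Let $t_1=\sum_Xh(X,X)$, and let $\bar t_1$ be the function on $M_2$
obtained by averaging $t_1$ over $M_1$. Interchanging the factors defines
$S_2$, $A_2$, $T_2$, $H_2$, $t_2$, $\bar t_2$.

We also view $h$ as a symmetric endomorphism of $TM$, and write
$hX=h_1X+kX$ and $hV=h_2V+kV$, where $h_1X,kV\in TM_1$ and
$kX,h_2V\in TM_2$. Thus $k$ is the off-diagonal block of $h$. Set
$\rho_1=\sum_V\Ric_{\bar g}(kV,kV)$ and
$\rho_2=\sum_X\Ric_{\bar g}(kX,kX)$. The Bochner formula for the $1$-forms
$h(\cdot,V)$ on the slices $M_1\times\{y\}$, and its counterpart on $M_2$,
give
\begin{equation}\label{eq: bochner}
\int |A_i|^2-\rho_i=\int |S_i|^2-|\dv_i k|^2,\qquad i=1,2,
\end{equation}
where $\dv_i$ is the divergence along $M_i$.

Part (3) of the next lemma is related to Walczak's integral formula for
mixed curvature~\cite{Wal}. The difference is that the two distributions
we integrate over are not orthogonal. To first order they are the normal
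bundles of the two families of slices.

\begin{lem}\label{lem: variation}
If $g$ has $\sec\ge 0$, then for $i=1,2$\newline
\textup{(1)} $\mu_i=H_i+O(\e^2)$, and the average of $H_i$ over $M_i$ is
$-\tfrac12d\bar t_i$;\newline
\textup{(2)} $\Delta\bar t_i\le C\e^2$, where
$\Delta=\operatorname{tr}\nabla^2$;\newline
\textup{(3)} $\int|S_i|^2+|T_i|^2\le
C\e\,\big(\e^2+\sup|H_1|+\sup|H_2|\big)$.
\end{lem}

\begin{proof}
Let $\nabla+\Lambda$ be the Levi-Civita connection of $g$, and put
\[
c(A,B,D)=g(\Lambda(A,B),D)=
\tfrac12\big((\nabla_Ah)(B,D)+(\nabla_Bh)(A,D)-(\nabla_Dh)(A,B)\big).
\]
In particular,
\begin{equation}\label{eq: c}
\begin{split}
c(X,Y,V)&=\big(S_1-\tfrac12T_1\big)(X,Y,V),\\
c(X,V,Y)&=\big(A_1+\tfrac12T_1\big)(X,Y,V).
\end{split}
\end{equation}
The second fundamental form of $M_1\times\{y\}$ is the normal part of
$\Lambda(X,Y)$, so $\mu_1=H_1+O(\e^2)$. Since
$H_1(V)=(\dv_1k)(V)-\frac12dt_1(V)$, part (1) follows.

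Let $R$, $\bar R$ be the curvature tensors of $g$, $\bar g$. The formula
for the curvature of $\nabla+\Lambda$ reads
\begin{equation}\label{eq: curv}
\begin{split}
R(A,B,D,E)={}&g(\bar R(A,B)D,E)+(\nabla_Ac)(B,D,E)-(\nabla_Bc)(A,D,E)\\
&+g(\Lambda(A,D),\Lambda(B,E))-g(\Lambda(B,D),\Lambda(A,E)).
\end{split}
\end{equation}
Since $\bar R(X,V)=0$, equations \eqref{eq: c} and \eqref{eq: curv} give
\begin{equation}\label{eq: mixed}
\begin{split}
\sum_{X,V}R(X,V,V,X)={}&\dv_1H_2-\tfrac12\Delta_2t_1
+\sum_{X,V}|\Lambda(X,V)|_g^2\\
&-g\Big(\sum_X\Lambda(X,X),\sum_V\Lambda(V,V)\Big),
\end{split}
\end{equation}
where $\Delta_2$ is the Laplacian along $M_2$. The left side is
nonnegative and the last two terms are $O(\e^2)$. Averaging over $M_1$
proves (2) for $i=1$, and $i=2$ is symmetric.

To prove (3) write $\approx$ for equality up to a constant multiple of
$\e(\e^2+\sup|H_1|+\sup|H_2|)$. Regard $R$ and $\bar R$ as symmetric forms
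on bivectors, with $R(A\wedge B,D\wedge E)=R(A,B,E,D)$, and consider
\[
\sigma=(X-hX)\wedge(V-hV).
\]
We have $R=\bar R+O(\e)$, and $\bar R$ annihilates mixed bivectors. Hence
\begin{equation}\label{eq: sigma}
\begin{split}
0\le R(\sigma,\sigma)={}&R(X\wedge V,X\wedge V)
-2R(hX\wedge V+X\wedge hV,\,X\wedge V)\\
&+\bar R(X\wedge kV,X\wedge kV)+\bar R(kX\wedge V,kX\wedge V)+O(\e^3).
\end{split}
\end{equation}
We sum over $X,V$ and integrate. The two terms involving $\bar R$
contribute $\int\rho_1+\rho_2$.

For the first term use \eqref{eq: mixed}, in which the divergences
integrate to zero. Up to $O(\e^2)$, the $TM_2$-component of
$\sum\Lambda(X,X)$ is $H_1$, and the $TM_1$-component of
$\sum\Lambda(V,V)$ is $H_2$. So the last term of \eqref{eq: mixed} is
$\approx 0$. As $A_i$ is skew and $T_i$ is symmetric in the first two
arguments, \eqref{eq: c} yields
\begin{equation}\label{eq: term1}
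\int\sum R(X\wedge V,X\wedge V)\approx
\sum_{i=1,2}\int|A_i|^2+\tfrac14|T_i|^2 .
\end{equation}

Next, by \eqref{eq: c} and \eqref{eq: curv},
\[
\sum_VR(Y,V,V,X)=(\nabla_YH_2)(X)
-\sum_V\big(\nabla_V(A_1+\tfrac12T_1)\big)(Y,X,V)+O(\e^2).
\]
Contracting with the symmetric tensor $h(X,Y)$ and integrating by parts,
we get
\begin{equation}\label{eq: term2}
\int\sum R(h_1X\wedge V,X\wedge V)\approx\tfrac12\int|T_1|^2 .
\end{equation}

Finally, $R(X,Y,V,X)=-R(X,Y,X,V)$, so that
\begin{align*}
R(X,Y,V,X)={}&-h(\bar R(X,Y)X,V)\\
&-(\nabla_Xc)(Y,X,V)+(\nabla_Yc)(X,X,V)+O(\e^2).
\end{align*}
Put $Y=kV$ and sum over $X,V$. The first term on the right becomes
$\rho_1$. After integration by parts the second becomes
$\langle S_1-\frac12T_1,S_1\rangle$, and the third becomes
$-\langle H_1,\dv_1k\rangle$. Thus
\begin{equation}\label{eq: term3}
\int\sum R(X\wedge kV,X\wedge V)\approx
\int\rho_1+|S_1|^2-\tfrac12\langle S_1,T_1\rangle .
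\end{equation}

Substitute \eqref{eq: term1}--\eqref{eq: term3}, and the versions of
\eqref{eq: term2}, \eqref{eq: term3} with the factors interchanged, into
\eqref{eq: sigma}. By \eqref{eq: bochner} the result is
\begin{align*}
0\le\int\sum R(\sigma,\sigma)
&\approx\sum_{i}\int|A_i|^2-\rho_i-2|S_i|^2+\langle S_i,T_i\rangle
-\tfrac34|T_i|^2\\
&=\sum_{i}\int-|S_i|^2+\langle S_i,T_i\rangle-\tfrac34|T_i|^2-|\dv_ik|^2\\
&\le-\sum_i\int\tfrac12|S_i|^2+\tfrac14|T_i|^2 .
\end{align*}
This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: rigidity}]
Replace $g_j$ by the metric $\phi_j^*g_j$ of Lemma~\ref{lem: gauge}.
Averaging the restriction of $g_j$ to $TM_1$ over $(M_2,b_2)$ gives a
metric on $M_1$, and similarly we get a metric on $M_2$. Let $\bar g_j$ be
the product of these two metrics. It is $\Gamma$-invariant and converges to
$b$. We apply the above notation to $g_j=\bar g_j+h$, and omit $j$. We have
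to show that $\eta=\|h\|_{L^2}$ vanishes for large $j$. If not, pass to a
subsequence with $\eta>0$. Note that $h\to 0$ in $C^\infty$.

First we claim that
\begin{equation}\label{eq: poincare}
\eta^2\le C\sum_{i=1,2}\int|S_i|^2+|T_i|^2 .
\end{equation}
For fixed $x$ the block $h_1(x,\cdot)$ is a vector valued function on $M_2$
with differential $T_1$ and with $b_2$-mean zero. So the Poincar\'e
inequality bounds $\|h_1\|_{L^2}$ by $C\|T_1\|_{L^2}$, and similarly for
$h_2$.

It remains to bound $\|k\|^2_{L^2}$ by $C\int|S_1|^2+|S_2|^2$. If this
fails, then along a subsequence we can rescale $k$ so that $\|k\|_{L^2}=1$
and $S_1,S_2\to 0$ in $L^2$. Since
$|\nabla k|^2=\sum_i|S_i|^2+|A_i|^2$, where $k$ is viewed as a section of
$T^*M_1\otimes T^*M_2$, formula \eqref{eq: bochner} bounds $\nabla k$ in
$L^2$. By Rellich's theorem $k$ subconverges to a nonzero
$\Gamma$-invariant tensor that satisfies $S_1=S_2=0$ weakly with respect to
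$b$. The equation $S_1=0$ says that the limit is
$\sum\omega_l\otimes\theta_l$, where the $\omega_l$ form a basis of the
Killing $1$-forms of $b_1$, and the $\theta_l$ are $1$-forms on $M_2$. Then
$S_2=0$ says that each $\theta_l$ is Killing. This contradicts the
hypothesis and proves \eqref{eq: poincare}.

Write $O(\eta^{s-})$ for a quantity that is $O(\eta^{s-\delta})$ for every
$\delta>0$. We use the interpolation inequality
\[
\|u\|_{C^m}\le C\|u\|_{L^1}^{1-\delta}\|u\|_{C^r}^{\delta},
\qquad r=r(m,\delta).
\]
It shows that a sequence of tensors that is bounded in $C^\infty$ and is
$O(\eta^{s-})$ in $L^1$ is $O(\eta^{s-})$ in every $C^m$ norm. In
particular, $\e=O(\eta^{1-})$.

The function $\Delta\bar t_i$ has integral zero, and by
Lemma~\ref{lem: variation}(2) it is bounded above by $O(\eta^{2-})$. So it
is $O(\eta^{2-})$ in $L^1$, and hence in $C^0$. The elliptic estimate
$|d\bar t_i|\le C\sup|\Delta\bar t_i|$ and Lemma~\ref{lem: variation}(1)
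now show that the averages of $\mu_i$ over the slices are $O(\eta^{2-})$.
By Lemma~\ref{lem: gauge}, on each slice $|\mu_i|$ is at most a fixed
multiple of the norm of its average. Hence $\mu_i$, and with it $H_i$, is
$O(\eta^{2-})$ in $C^0$.

Now Lemma~\ref{lem: variation}(3) and \eqref{eq: poincare} give
$\eta^2=O(\eta^{3-})$, which is impossible because $0<\eta\to 0$.
\end{proof}

\section{Components that consist of local products}\label{sec: closed}

Let a finite group $\Gamma$ act on closed simply-connected manifolds
$M_1,\dots,M_m$. We call these $\Gamma$-manifolds \emph{disjoint} if for
every choice of invariant metrics $b_i$ of $\sec\ge 0$ no two of the real
$\Gamma$-representations $\K(M_i,b_i)$ have a common irreducible summand.
Real representations of $\Gamma$ are self-dual, so this means that the
tensor product of any two of them has no nonzero invariant vector.

Suppose that $\Gamma$ acts freely on $M_1\times\dots\times M_m$, with
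quotient $M$. Let $\PP\subset\RR(M)$ be the set of metrics that are
isometric to the quotient of a product of invariant metrics on the $M_i$.

\begin{prop}\label{prop: clopen}
If $M_1,\dots,M_m$ are disjoint, then $\PP$ is open and closed in
$\RR(M)$. Thus its image in $\MM(M)$ is a union of connected components.
\end{prop}

\begin{proof}
Suppose $g_j\to g\in\PP$. After applying a diffeomorphism we may assume
that $g$ lifts to a product of invariant metrics. For a Riemannian product
of closed manifolds, the space of Killing fields is the direct sum of those
of the factors. So Theorem~\ref{thm: rigidity} applies to $M_1$ and
$M_2\times\dots\times M_m$. The resulting metrics on these two manifolds
are invariant, have $\sec\ge 0$, and converge to the corresponding factors
of $g$. By induction on $m$ we get $g_j\in\PP$ for large $j$, and the
factors of $g_j$ converge to those of $g$. Thus $\PP$ is open.

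Now suppose that $g_j\in\PP$ and $g_j\to g$. Each $g_j$ comes with an
identification of the deck group with $\Gamma$, and we may assume that it
does not depend on $j$. The orthogonal projections of $TM$ onto the $m$
factor distributions of $g_j$ are $g_j$-parallel, so they subconverge in
$C^\infty$ to $g$-parallel projections. By the de Rham decomposition
theorem the universal cover of $(M,g)$ is a product
$M_1'\times\dots\times M_m'$, on which $\Gamma$ acts factorwise.

Fix a slice $M_i'\times\{z\}$, and restrict to it the $g_j$-projection onto
$M_i$. For large $j$ this is a local diffeomorphism, and hence a
diffeomorphism $M_i'\to M_i$. Use it to transport the action on $M_i$ to
$M_i'$. The transported action of $\gamma\in\Gamma$ differs from the given
one by the map from $M_i'\times\{\gamma z\}$ to $M_i'\times\{z\}$ that
slides along the fibers of the $g_j$-projection. This map converges to the
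identity in $C^1$. Since $C^1$-close actions of a finite group on a closed
manifold are conjugate~\cite{GK}, the $\Gamma$-manifolds $M_i'$ and $M_i$
are equivariantly diffeomorphic. Thus $g\in\PP$.

The last claim holds because $\PP$ is invariant under diffeomorphisms.
\end{proof}

Disjointness is easy to check for spheres of dimension $2$ and $3$.

\begin{lem}\label{lem: spheres}
Let $W$ be an orthogonal representation of $\Gamma$ of dimension $3$ or
$4$, and let $b$ be an invariant metric of $\sec\ge 0$ on $S(W)$. Then
$\K(S(W),b)$ is isomorphic to a subrepresentation of $\Lambda^2W$.
Moreover, $b$ can be joined through invariant metrics of $\sec\ge 0$ to a
metric that is equivariantly isometric to the round one.
\end{lem}

\begin{proof}
The normalized Ricci flow starting at $b$ preserves $\sec\ge 0$ and all
isometries of $b$, and converges to a metric of constant
curvature~\cite{Ham82, Ham86, Ham88, Cho}. Up to scale the limit is
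equivariantly isometric to $S(W')$ for some orthogonal representation $W'$.
Thus $\K(S(W),b)$ embeds in $\Lambda^2W'$. By a theorem of de
Rham~\cite{dR}, orthogonal transformations of a sphere that are conjugate
by a diffeomorphism are linearly conjugate. Hence $W$ and $W'$ have the
same character, and $W'\cong W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: closed}]
(i) Let $\mathbb H$ be the representation of $I$ on the quaternions by left
multiplication. Then
\[
\Lambda^2\mathbb H\cong\alpha\oplus\R^3,\qquad
\Lambda^2\beta\cong\beta,\qquad
\Lambda^2(\beta\oplus\R)\cong\beta\oplus\beta,
\]
where $I$ acts trivially on $\R^3$. By Lemma~\ref{lem: spheres},
$S(\mathbb H)$ is disjoint from $S(\beta)$ and from $S(\beta\oplus\R)$. So
the image of $\PP$ in $\MM(M)$ is open and closed, and by the same lemma it
is path-connected. It is therefore the component of the twisted metric.

For a metric in $\PP$ the deck group acts nontrivially on both de Rham
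factors of the universal cover. For the standard metric it acts trivially
on one of them. By uniqueness of the de Rham decomposition the standard
metric is not in $\PP$.

(ii) The trivial principal $SO_3$-bundle $Q$ over $P$ carries the trivial
connection, and a flat connection with holonomy $\beta$. Join them by a
line segment $\theta_t$. Give $Q$ the connection metric determined by
$\theta_t$, the round metric on $P$, and a bi-invariant metric on $SO_3$
scaled by a factor $s$. Give $M=Q\times_{SO_3}S^k$ the quotient metric,
where $S^k$ is round of radius $s$.

As $s\to 0$, these metrics on $M$ have $\sec\ge-o(1)$, by the computation
proving~\cite[Theorem 0.18]{FY}, and their diameters tend to that of $P$.
They are connection metrics over $P$ whose totally geodesic fibers are
rescalings of a fixed positively curved Cheeger deformation of $S^k$. So
they have $\Ric>0$ for small $s$~\cite[9.70]{Bes}. Both estimates are
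uniform in $t$. At the ends of the segment the metrics are local products
of $\sec\ge 0$. They lie in the components of the standard and the twisted
metric, respectively, by Lemma~\ref{lem: spheres}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: Y}]
We first construct representations $W_1,\dots,W_m$ of $\Gamma=\Z_2^8$, of
dimension $3$ or $4$, such that

$(*)$ $\Gamma$ acts freely on $S(W_1)\times\dots\times S(W_m)$, and the
$\Lambda^2W_i$ have no trivial summands and pairwise no common summands.

Identify $\Gamma$ with the vector space $\mathbb F_{16}^2$. It is the union
of its $17$ lines $\ell$. The annihilators $\ell^\perp$ in the character
group are isomorphic to $\Z_2^4$, and meet pairwise trivially. Each
$\ell^\perp\cong\mathbb F_4^2$ contains five subgroups isomorphic to
$\Z_2^2$ that meet pairwise trivially. For each such subgroup $\Pi$ let
$U_\Pi$ be the sum of its three nontrivial characters, so that
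$\Lambda^2U_\Pi\cong U_\Pi$.

For each $\ell$ pick four of these subgroups $\Pi_1,\dots,\Pi_4$, and four
characters $\chi_1,\dots,\chi_4$ of $\Gamma$ whose restrictions generate
the character group of $\ell$. Take the four representations
$\chi_l\otimes U_{\Pi_l}$, whose exterior squares are $U_{\Pi_l}$. A
nonzero $\gamma\in\ell$ has $\chi_l(\gamma)=-1$ for some $l$, and then it
acts on $\chi_l\otimes U_{\Pi_l}$ as $-1$. So these $68$ representations
satisfy $(*)$.

Given any family satisfying $(*)$, let $(Y,g_Y)$ be the quotient of the
product of the round spheres $S(W_i)$. By Lemma~\ref{lem: spheres} and
Proposition~\ref{prop: clopen}, every metric in the component of $g_Y$ is
the quotient of a product of invariant metrics on the spheres. Its Killing
fields embed in $(\bigoplus\Lambda^2W_i)^\Gamma=0$. This proves (i).

For (ii) let $\Gamma$ act trivially on $X$. It then acts trivially on the
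Killing fields of any metric on $X$, so $X,S(W_1),\dots,S(W_m)$ are
disjoint. The corresponding set $\PP\subset\RR(X\times Y)$ is open and
closed, and contains $g+g_Y$. Hence it contains $g'+g_Y$.

To a metric in $\PP$ assign the product of those irreducible de Rham
factors of its universal cover on which the deck group acts trivially. This
is the factor $X$, because $\Gamma$ acts nontrivially on each sphere. We
get a map $\PP\to\MM(X)$ that is invariant under diffeomorphisms, and is
continuous by the first paragraph of the proof of
Proposition~\ref{prop: clopen}. It sends $g+g_Y$ to $(X,g)$, and $g'+g_Y$
to $(X',g')$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: infinite}]
In the above construction $17$ subgroups $\Pi$ were left unused. For any of
them we can add $U_\Pi$ or $U_\Pi\oplus\R$ to the family without violating
$(*)$. This gives manifolds $Y$ of every dimension from $138$ to $187$.
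Property $(*)$ also passes to products of such manifolds, with $\Gamma$
replaced by a power of $\Z_2^8$. So Theorem~\ref{thm: Y}(ii) holds for some
$Y$ with finite fundamental group in every sufficiently large dimension.

By~\cite{KS, KPT} and~\cite[Section 2]{BKS} there is a closed
simply-connected $7$-manifold $X$ with metrics $g_1,g_2,\dots$ in pairwise
different components of $\MM(X)$. The metrics $g_l+g_Y$ then lie in
pairwise different components of $\MM(X\times Y)$. To join two of them
through positive scalar curvature, shrink $g_Y$ until its scalar curvature
dominates that of every metric on the segment between the two metrics on
$X$. Then move along this segment, and expand $g_Y$ again.
\end{proof}

\section{Souls with flat normal bundle}\label{sec: open}

We recall some facts about a soul $\Sigma$ of an open complete manifold $N$
of $\sec\ge 0$. By Sharafutdinov~\cite{Sha}, each compact subset of $N$ can
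be moved into $\Sigma$ by a homotopy of distance non-increasing maps that
starts at the inclusion. By Perelman~\cite{Per}, exponentiating a parallel
normal field along a geodesic in $\Sigma$ gives a flat totally geodesic
strip. Also, the projection $p$ of a tubular neighborhood onto $\Sigma$ is
a Riemannian submersion, whose horizontal distribution is that of the
normal connection. Finally, if the normal bundle is flat and $\pi_1(N)$ is
finite, then the universal cover of $N$ is a Riemannian product
$\tilde\Sigma\times F$~\cite{Str, Yim}.

The following lemma is a variant of the results on continuity of souls
in~\cite{KPT, BKS, BFK}, and uses their observation on distance
non-increasing self-maps of the soul.

\begin{lem}\label{lem: souls}
Let $g_j\to g$ in $\RR(N)$, and let $\Sigma_j$, $\Sigma$ be souls of $g_j$,
$g$. If $\Sigma$ has no nonzero parallel normal field, then $\Sigma_j$
converges smoothly to $\Sigma$.
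\end{lem}

\begin{proof}
Fix a small $s>0$, and apply the Sharafutdinov homotopy of $g_j$ to
$\Sigma$. Suppose that for infinitely many $j$ it leaves the open
$s$-neighborhood of $\Sigma$, and stop it at the first time this happens.
The resulting maps subconverge to a distance non-increasing map
$f\co\Sigma\to(N,g)$ that is homotopic to the inclusion, and whose maximal
distance from $\Sigma$ is $s$.

The map $p\circ f$ is a distance non-increasing surjection of the compact
space $\Sigma$ onto itself, and hence is an isometry. Thus
$f\circ(p\circ f)^{-1}$ is a distance non-increasing section of the
Riemannian submersion $p$. It is then horizontal almost everywhere, so it
is the exponential of a nonzero parallel normal field. This is a
contradiction.

The homotopy ends with a homotopy equivalence $\Sigma\to\Sigma_j$, which is
onto. So $\Sigma_j$ lies in the $s$-neighborhood of $\Sigma$ for large $j$.
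As $s$ is arbitrary and $\Sigma_j$ is totally geodesic, geodesics of
$\Sigma_j$ subconverge to geodesics of $\Sigma$. Hence the tangent spaces
of $\Sigma_j$ converge to those of $\Sigma$, and $p|_{\Sigma_j}$ is a
covering. Being a homotopy equivalence, it is a diffeomorphism. The
convergence is smooth because locally $\Sigma_j$ is the exponential image
of its tangent space.
\end{proof}

Let $N=P\times\R^3$. Denote by $\OO\subset\RR(N)$ the set of metrics that
have a soul $\Sigma$ with the following property: for some identification
of the deck group with $I$, the universal cover $\tilde\Sigma$ is
equivariantly diffeomorphic to $S(\mathbb H)$, and the normal bundle of
$\Sigma$ is flat with holonomy $\beta$. The set $\OO$ is invariant under
diffeomorphisms. It contains the twisted metric and not the standard one,
so Theorem~\ref{thm: open} follows from the next proposition.

\begin{prop}
The set $\OO$ is open and closed in $\RR(N)$.
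\end{prop}

\begin{proof}
If $g\in\OO$, then $\tilde N=\tilde\Sigma\times F$, and $I$ acts
factorwise. The preimage of the soul is $\tilde\Sigma\times\{o\}$, where
$o\in F$ is a fixed point with isotropy representation $\beta$. The
distance from the soul has no critical points outside the soul. Averaging a
gradient-like vector field therefore shows that $F$ is equivariantly
diffeomorphic to $\beta$. In particular, $o$ is the only fixed point.

\emph{Openness.} Let $g_j\to g\in\OO$. Since $\beta$ has no invariant
vector, $\Sigma_j\to\Sigma$ smoothly by Lemma~\ref{lem: souls}. Fix $r>0$
so small that the $r$-sphere about $o$ in $F$ is strictly convex and lies
within the injectivity radius. The boundaries $L_j$ of the
$r$-neighborhoods of $\Sigma_j$ converge smoothly to the boundary $L$ of
the $r$-neighborhood of $\Sigma$. The metric of $L$ belongs to the set
$\PP$ of the pair $S(\mathbb H)$, $S(\beta)$.

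As in~\cite{GW}, the hypersurfaces $L_j$ are convex for large $j$. Indeed,
Perelman's flat strips show that the shape operator of $L_j$ vanishes on
the $3$-dimensional horizontal distribution $\mathcal D$. Its other two
eigenvalues are positive, because this is so for $L$. By the Gauss equation
$L_j$ has $\sec\ge 0$.

By Theorem~\ref{thm: rigidity} and Lemma~\ref{lem: spheres}, the universal
cover of $L_j$ is a Riemannian product $M_1\times M_2$, with factors
equivariantly diffeomorphic to $S(\mathbb H)$ and $S(\beta)$. Moreover, the
product structures converge to that of $L$. Hence for large $j$ the
distribution $\mathcal D$ is at each point the graph of a linear map
$a\co TM_1\to TM_2$.

Let $X\in TM_1$ and $V\in TM_2$ be nonzero. Their span has zero curvature
in $L_j$, so by the Gauss equation the second fundamental form is
degenerate on it. This form is positive semidefinite with kernel
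$\mathcal D$, so the span contains a nonzero vector of $\mathcal D$. This
means that $a(X)$ is a multiple of $V$. Since $V$ is arbitrary and
$\dim M_2=2$, we get $a=0$.

Thus $\mathcal D=TM_1$ is integrable, and the normal bundle of $\Sigma_j$
is flat. Furthermore, $M_1$ is equivariantly diffeomorphic to
$\tilde\Sigma_j$, and $M_2$ is equivariantly diffeomorphic to the unit
sphere of the holonomy representation. By~\cite{dR} this representation is
$\beta$, and $g_j\in\OO$.

\emph{Closedness.} Let $g_j\in\OO$ converge to $g$, and write
$(\tilde N,g_j)=\tilde\Sigma_j\times F_j$. As in the proof of
Proposition~\ref{prop: clopen}, after passing to a subsequence the parallel
distributions converge. We get a splitting $(\tilde N,g)=M_1\times F$ into
two $3$-manifolds, on which $I$ acts factorwise.

The fixed sphere $S^3\times\{0\}\subset\tilde N$ projects onto each
$\tilde\Sigma_j$, so the diameters of the $\tilde\Sigma_j$ are uniformly
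bounded. Hence $M_1$ is compact. The argument of
Proposition~\ref{prop: clopen} then shows that $M_1$ is equivariantly
diffeomorphic to $S(\mathbb H)$.

The concave functions used in the soul construction for $g$ are constant
along the compact factor $M_1$. So a soul of $g$ has the form
$(M_1\times\{o\})/I$, where $o\in F$ is a fixed point. Its normal bundle is
flat, and its holonomy is the isotropy representation at $o$.

For large $j$ the projection of a slice $\{x\}\times F$ to $F_j$ identifies
a small ball about $o$ with an open set in $F_j$. Under these
identifications the actions on $F_j$ converge smoothly near $o$ to the
action on $F$. The center of mass of the orbit of $o$ is then a fixed point
in $F_j$, and the isotropy representations at these points converge to the
one at $o$. But $F_j$ has only one fixed point, and its isotropy
representation is $\beta$. Hence $g\in\OO$.
\end{proof}

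\begin{proof}[Proof of Corollary~\ref{cor: converse}]
We use the observation of \"Ozaydin--Walschap~\cite{OW} that the normal
curvature $\Omega$ of a soul $\Sigma$ vanishes on planes of zero curvature.
It follows by applying O'Neill's formula to $p$.

If $\Sigma$ lies in the twisted component, then by
Theorem~\ref{thm: closed} and its proof $\Sigma$ is locally a product of
two $3$-manifolds. So $\Omega$ vanishes on mixed planes, and is a sum of
forms of bidegrees $(2,0)$ and $(0,2)$. Its Pfaffian then has no component
of bidegree $(3,3)$, and hence vanishes. Thus $\Sigma$ has self-intersection
number zero in $N$. But $\Sigma$ represents a generator of $H_6(N)$, whose
self-intersection number is the Euler number of the given bundle, up to
sign. This is a contradiction.
\end{proof}

\begin{prob}
Find a closed simply-connected manifold with two metrics of $\sec\ge 0$ and
$\Ric>0$ that lie in different components of $\MM$, and can be joined
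through metrics of $\Ric>0$.
\end{prob}

\begin{prob}
Does the manifold $N$ of Corollary~\ref{cor: converse} admit any complete
metric of $\sec\ge 0$?
\end{prob}

\end{document}
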